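\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[leqno]{amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\pp{\mathbb{P}}
\def\clo{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\p{\partial}
\def\dbar{\bar{\partial}}
\def\ddb{\partial\bar{\partial}}
\def\ud{\mathrm{d}}
\def\tr{\mathrm{Tr}}
\def\vol{\mathrm{vol}}
\def\eps{\varepsilon}

\begin{document}

\title{\textbf{Infinitely Many Simply Connected Solutions\\ to the Strominger System}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Supersymmetric compactifications of the heterotic string with flux are governed by the equations of Hull and Strominger \cite{hull,strominger}. For a geometer, these equations propose a replacement for the Calabi-Yau metric on complex 3-folds which have trivial canonical bundle but no K\"ahler metric.

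The background is a compact complex 3-fold $X$ with a holomorphic volume form $\Omega$, together with a constant $\alpha'>0$. The unknowns are a Hermitian metric $\omega$, a Hermitian holomorphic vector bundle $E$ with curvature $F$, and a unitary connection $\nabla$ on $(T^{1,0}X,\omega)$ with curvature $R$. They are required to satisfy
\begin{gather}
\label{hym}F\wedge\omega^2=0,\qquad F^{0,2}=F^{2,0}=0,\\
\label{ac}i\ddb\omega=\frac{\alpha'}{4}\left(\tr(R\wedge R)-\tr(F\wedge F)\right),\\
\label{cb}\ud(\|\Omega\|_\omega\,\omega^2)=0.
\end{gather}
There are two common ways to specify $\nabla$. One is to take the Chern connection. The other is to require $\nabla$ to be an instanton:
\begin{equation}\label{inst}
R\wedge\omega^2=0,\qquad R^{0,2}=R^{2,0}=0.
\end{equation}
Condition (\ref{inst}) is the one under which a solution of (\ref{hym})--(\ref{cb}) also solves the heterotic equations of motion \cite{fiuv,ivanov}, and we impose it throughout.

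K\"ahler Calabi-Yau 3-folds carry solutions \cite{agf,cpy}, but it is not known whether they have infinitely many topological types. Fei, Huang and Picard \cite{fhp} proved that non-K\"ahler solutions do, with unbounded Betti numbers. They use the Chern connection on generalized Calabi-Gray manifolds that satisfy a hemisphere condition. These manifolds are diffeomorphic to $\Sigma\times T^4$ or $\Sigma\times K3$, where $\Sigma$ is a surface of genus at least three, so their fundamental groups are infinite. The same is true of the invariant solutions in \cite{fiuv,ouv}.

Much less is known in the simply connected case. The non-K\"ahler examples are the torus bundles over K3 surfaces of Fu and Yau \cite{fy}, on which Garcia-Fernandez \cite{gf} also solved (\ref{hym})--(\ref{inst}), and the torus fibrations over K3 orbifolds of Fino, Grantcharov, Vezzoni and Medel \cite{fgv,fgm}. All of them are diffeomorphic to $\#_r(S^2\times S^4)\#_{r+1}(S^3\times S^3)$ with $r\leq22$, and this bound is inherent in the construction \cite{fgm}. To our knowledge, only finitely many simply connected topological types have been shown to carry solutions, for either choice of $\nabla$.

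We show that there are infinitely many.

\begin{thm}\label{main}~\\
For each odd integer $N\geq1$ there is a compact, simply connected, non-K\"ahler Calabi-Yau 3-fold $Y_N$ with the following properties.
\begin{enumerate}
\item[(a)] $b_2(Y_N)=18$, $b_3(Y_N)=38$, and the elements of odd order in $H_2(Y_N;\Z)$ form a group isomorphic to $\Z/N$.
\item[(b)] For every $\alpha'>0$, the system (\ref{hym})--(\ref{inst}) has a smooth solution on $Y_N$, with a gauge bundle of rank three and trivial determinant.
\end{enumerate}
In particular, the Strominger system and the heterotic equations of motion can be solved on simply connected compact 3-folds of infinitely many homotopy types.
\end{thm}

The mechanism behind Theorem \ref{main} also applies to the torus-fibered manifolds of \cite{fhp}. There it needs no hemisphere condition.

\begin{thm}\label{cg}~\\
Every generalized Calabi-Gray manifold with fiber $T^4$ carries, for every $\alpha'>0$, an explicit solution of (\ref{hym})--(\ref{inst}) with flat gauge bundle and constant $\|\Omega\|_\omega$.
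\end{thm}

Both theorems concern the instanton form of the system. We do not know whether they hold for the Chern connection, or whether simply connected solutions can have unbounded Betti numbers.

The 3-fold $Y_N$ is a crepant resolution of a quotient of an Iwasawa manifold. The key observation is that its tangent bundle is topologically a sum of line bundles, in such a way that all the curvature created by the resolution can be cancelled \emph{exactly} by the gauge bundle. What remains is a system for a metric and a single closed $(1,1)$-form, which we solve by gluing.

Several ingredients come from earlier work. Becker, Tseng and Yau \cite{bty} raised the problem of solving the Strominger system on resolutions of non-K\"ahler orbifolds. Giusti and Spotti \cite{gs} treated equation (\ref{cb}) alone, for isolated singularities. Other quotients of the Iwasawa manifold appear in \cite{st}, and simply connected non-K\"ahler 3-folds are obtained by resolving orbifolds in \cite{fp}. Abelian instantons on nilmanifolds are used in \cite{fiuv}, and sums of line bundles as holomorphic structures on $T^{1,0}X$ are considered in \cite{gfgm}. The idea of deforming within an Aeppli class, so that (\ref{ac}) is preserved and the remaining equations become elliptic, is taken from \cite{grst}. The weighted estimates follow the pattern of Kummer constructions \cite{joyce,bm,walpuski}.

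\section{Abelian Reduction of the Strominger System and Its Solutions}

\subsection{The Twisted Kummer Construction}\label{construction}

Fix an odd integer $N\geq 1$ and put $K=4N$. Let $H$ be $\C^3$ with the group law
\[(a,b,c)\cdot(z_1,z_2,z_3)=(a+z_1,\ b+z_2,\ c+z_3+Kaz_2).\]
Let $\Gamma=\Z[i]^3$ and $W=\Gamma\backslash H$. The map $(z_1,z_2)$ makes $W$ a principal $T^2$-bundle over $T^4$. For a parameter $0<\delta\leq1$, to be fixed in Subsection \ref{orbifold}, set $\lambda=K\delta$ and
\[\theta^1=\ud z_1,\qquad\theta^2=\ud z_2,\qquad\theta^3=\delta(\ud z_3-Kz_1\ud z_2),\qquad\Omega=\theta^1\wedge\theta^2\wedge\theta^3.\]
These forms are holomorphic and left-invariant, and $\ud\theta^3=-\lambda\,\theta^1\wedge\theta^2$.

Consider the automorphisms
\[\sigma_1(z)=(z_1,-z_2,-z_3),\quad\sigma_3(z)=(-z_1,\tfrac12-z_2,z_3),\quad\tau(z)=(z_1,z_2+\tfrac i2,z_3)\]
of the complex manifold $H$. They conjugate the left translation by $(a,b,c)$ to the left translations by $(a,-b,-c)$, $(-a,-b,c+Ka/2)$ and $(a,b,c-iKa/2)$ respectively. Hence they descend to $W$, where they are commuting involutions. Put
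\[G=\langle\sigma_1,\sigma_3\rangle\cong(\Z/2)^2\subset\mathrm{Aut}(W),\qquad\Pi=\langle\Gamma,\sigma_1,\sigma_3\rangle\subset\mathrm{Aut}(\C^3).\]
For $g\in G$ we have $g^*\theta^j=\chi_j(g)\theta^j$, where $(\chi_1,\chi_2,\chi_3)$ equals $(1,-1,-1)$ on $\sigma_1$ and $(-1,-1,1)$ on $\sigma_3$. So $G$ preserves $\Omega$. The map $\tau$ preserves each $\theta^j$.

The element $\sigma_1\sigma_3$ shifts $z_2$ by $-\frac12$, so it acts freely on $W$. The nontrivial elements of $\Pi$ with fixed points are the following involutions, where $a,b,c\in\Z[i]$.

\medskip
\noindent\emph{Type 1.} The involution $(0,b,c)\sigma_1$ fixes the line $\{z_2=b/2,\ z_3=c/2\}$. Near it we use the coordinates
\[t=z_1,\qquad x=z_2-b/2,\qquad y=\delta(z_3-c/2-Kz_1x),\]
in which $(\theta^1,\theta^2,\theta^3)=(\ud t,\ \ud x,\ \ud y+\lambda x\,\ud t)$.

\medskip
\noindent\emph{Type 3.} The involution $(a,b,Na(2b-1))\sigma_3$ fixes the line $\{z_1=a/2,\ z_2=b/2+1/4\}$. Near it we use
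\[x=z_1-a/2,\qquad y=z_2-b/2-1/4,\qquad t=\delta(z_3-Kay/2),\]
in which $(\theta^1,\theta^2,\theta^3)=(\ud x,\ \ud y,\ \ud t-\lambda x\,\ud y)$.

\medskip
The two types do not meet, since $\mathrm{Re}\,z_2$ lies in $\frac12\Z$ on the first and in $\frac14+\frac12\Z$ on the second. Write $w=(x,y)$. In both cases $\Omega=\ud t\wedge\ud x\wedge\ud y$, and the stabilizer of the line in $\Pi$ is generated by $(t,w)\mapsto(t,-w)$ and a lattice of translations in $t$. There are 16 fixed elliptic curves of each type in $W$, and $\sigma_1\sigma_3$ identifies them in pairs. Thus $W/G$ is singular along 16 disjoint elliptic curves $C$, each with a neighborhood biholomorphic to
\[C\times\{|w|<r_0\}/\pm1.\]

Let $\widehat W$ be the blow-up of $W$ along the fixed curves, and define
\[Y=Y_N=\widehat W/G.\]
This is the resolution of $W/G$ which replaces each $\C^2/\pm1$ by $T^*\pp^1$. One of the two standard charts on $T^*\pp^1$ is $(v,\nu)$, where
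\begin{equation}\label{chart}
x=s,\qquad y=s\nu,\qquad v=s^2,
\end{equation}
and the other is obtained by exchanging $x$ and $y$. Since $\ud x\wedge\ud y=\frac12\ud v\wedge\ud\nu$, the form $\Omega$ extends to a holomorphic volume form on $Y$.

The exceptional divisor $D$ has 16 components $C\times\pp^1$. We split it by type as $D=D_1+D_3$. We also split it as $D=D_++D_-$, according to whether $\mathrm{Im}\,z_2$ is $0$ or $\frac12$ modulo $\Z$. The involution $\tau$ acts on $Y$ and exchanges $D_+$ with $D_-$. We choose the coordinates $(t,x,y)$ along $D_+$ and transport them to $D_-$ by $\tau$.

\subsection{Topology of the Resolution}

\begin{prop}\label{top}~\\
The 3-fold $Y_N$ is simply connected and non-K\"ahler, and it satisfies Theorem \ref{main}(a).
\end{prop}
\begin{proof}
Armstrong's theorem \cite{armstrong} says that if a group acts properly discontinuously on a simply connected manifold, then the fundamental group of the orbit space is the quotient by the subgroup generated by the elements with fixed points. The involutions $(0,b,c)\sigma_1$ and $(a,0,-Na)\sigma_3$ generate $\Pi$, so $W/G=\Pi\backslash\C^3$ is simply connected. Both $\C^2/\pm1$ and $T^*\pp^1$ are simply connected, so by van Kampen's theorem the resolution does not change the fundamental group.

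Let $A=\Z[\frac12]$. The transfer and the blow-up formula give
\begin{equation}\label{blowup}
H^k(Y;A)=H^k(W;A)^G\oplus\bigoplus_CH^{k-2}(C;A).
\end{equation}
We compute the first summand from the $G$-invariant part of the Leray spectral sequence of $W\to T^4$. Before taking invariants, $E_2$ is the exterior algebra on $\eta_1,\dots,\eta_6$, where $\eta_{2j-1}$ and $\eta_{2j}$ are the classes of $\mathrm{Re}\,\ud z_j$ and $\mathrm{Im}\,\ud z_j$ and transform by $\chi_j$. Up to a common sign,
\[d_2\eta_5=K(\eta_1\eta_3-\eta_2\eta_4),\qquad d_2\eta_6=K(\eta_1\eta_4+\eta_2\eta_3).\]
The invariants of total degree two are spanned by $\eta_1\eta_2$, $\eta_3\eta_4$ and $\eta_5\eta_6$. Those of total degree three have rank eight and lie in $E_2^{2,1}$. Therefore $H^3(W;A)^G$ is the middle cohomology of
\[A\cdot\eta_5\eta_6\xrightarrow{\ d_2\ }A^8\xrightarrow{\ d_2\ }A\cdot\eta_1\eta_2\eta_3\eta_4.\]
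The first map sends the generator to $K$ times a primitive vector, and the second map is nonzero. Hence
\[H^2(W;A)^G=A\,\eta_1\eta_2\oplus A\,\eta_3\eta_4,\qquad H^3(W;A)^G\cong A^6\oplus\Z/N.\]
The torsion subgroups of $H_2(Y;\Z)$ and $H^3(Y;\Z)$ are isomorphic, so (a) follows from (\ref{blowup}).

Finally, $H^2(Y;\R)$ is spanned by classes coming from $T^4$ and by the components of $D$. All of them vanish on the image in $Y$ of a general fiber of $W\to T^4$. This image is a compact holomorphic curve, so $Y$ is not K\"ahler.
\end{proof}

Because of the torsion, we need the Chern classes of $Y$ with integer coefficients.

\begin{prop}\label{chern}~\\
There is a holomorphic line bundle $L$ on $Y$ with $L^2\cong\clo(D_+-D_-)$ such that, with $\ell=c_1(L)$,
\[c(Y)=(1+\ell)^2(1-2\ell)\quad\textrm{in }H^*(Y;\Z).\]
\end{prop}
\begin{proof}
Let $A_j$ be the line bundle on $Y$ whose local sections are the holomorphic functions on $\widehat W$ that transform by $\chi_j$. Along a component of $D$ whose involution has $\chi_j=-1$, it is generated by the coordinate $s$ of (\ref{chart}). Elsewhere it is generated by a nowhere vanishing function. Hence
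\[A_3^2\cong\clo(-D_1),\qquad A_1^2\cong\clo(-D_3),\qquad A_2\cong A_1\otimes A_3.\]

Let $Z_1,Z_2,Z_3$ be the frame dual to $\theta^1,\theta^2,\theta^3$. We claim that $(f_j)\mapsto\sum f_jZ_j$ is an isomorphism
\[A_1\oplus A_2\oplus A_3\cong T_Y(-\log D)\]
onto the sheaf of vector fields tangent to $D$. This is clear away from $D$. In the chart (\ref{chart}), the sheaf $T_Y(-\log D)$ has the frame
\[\p_t,\qquad s\p_x=2v\p_v-\nu\p_\nu,\qquad s\p_y=\p_\nu,\]
and similarly in the other chart. The images of the generators of the $A_j$ are
\[\p_t-\lambda\tfrac xs\,s\p_y,\quad s\p_x,\quad s\p_y\quad\textrm{(type 1)},\qquad\quad s\p_x,\quad s\p_y+\lambda sx\,\p_t,\quad\p_t\quad\textrm{(type 3)}.\]
Since $x/s$ and $sx$ are holomorphic functions of $(v,\nu)$ in both charts, these are frames as well.

Both $T_Y$ and $\clo(D)$ surject onto $\clo_D(D)$, with kernels $T_Y(-\log D)$ and $\clo$. Their fiber product is thus an extension of $T_Y$ by $\clo$, and also an extension of $\clo(D)$ by $T_Y(-\log D)$. Extensions of vector bundles split smoothly. With $a=c_1(A_3)$ and $b=c_1(A_1)$, we obtain
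\[c(Y)=(1+a)(1+b)(1+a+b)(1-2a-2b).\]

The functions $\sin(2\pi\mathrm{Re}\,z_2)$ and $\cos(2\pi\mathrm{Re}\,z_2)$ transform by $\chi_3$ and $\chi_1$. The open set where the first is nonzero misses $D_1$, and there it trivializes $A_3$ continuously. Likewise, the second trivializes $A_1$ wherever it is nonzero. These two open sets cover $Y$, so $ab=0$. With $p=a+b=c_1(A_2)$, this gives
\[c(Y)=(1+p)^2(1-2p)=1-3p^2-2p^3.\]

Set $L=A_2\otimes\clo(D_+)$. Then $L^2\cong\clo(D_+-D_-)$. Since $2p=-[D]$ and $D_+\cap D_-=\emptyset$, we have
\[\ell^2=p^2-[D][D_+]+[D_+]^2=p^2.\]
The normal bundle of each component $C\times\pp^1$ is pulled back from $\pp^1$, so its triple self-intersection is zero. Hence $\ell^3=p^3=0$ in $H^6(Y;\Z)=\Z$, and the formula follows.
\end{proof}

\subsection{Abelian Reduction of the Anomaly Equation}

We call $(\omega,\Phi)$ an \emph{abelian pair} if $\omega$ is a Hermitian metric, $\Phi$ is a closed real $(1,1)$-form, and
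\begin{equation}\label{pair}
\ud(\|\Omega\|_\omega\,\omega^2)=0,\qquad\Phi\wedge\omega^2=0,\qquad i\ddb\omega=-\Phi\wedge\Phi.
\end{equation}

\begin{prop}\label{reduction}~\\
Suppose that $Y$ carries a $\tau$-invariant abelian pair $(\omega,\Phi)$ such that $[\Phi]$ is a real multiple of a rational class. Then Theorem \ref{main}(b) holds.
\end{prop}
\begin{proof}
The form $\Psi=\|\Omega\|_\omega\,\omega^2$ is closed and $\tau$-invariant, so
\[2\int_Y\ell\wedge\Psi=\int_{D_+}\Psi-\int_{D_-}\Psi=0.\]
The operator $f\mapsto i\ddb f\wedge\Psi$ is elliptic and formally self-adjoint, and its kernel consists of the constants. So $L$ has a Hermitian metric whose curvature $\Theta$ satisfies $\Theta\wedge\omega^2=0$.

Choose $\kappa>0$ so that $[\kappa\Phi/2\pi]$ is the image of an integral class $m$. Since $\Phi\wedge\Phi$ is exact, $m^2$ is torsion. After multiplying $\kappa$ and $m$ by a positive integer, we may assume that $m^2=0$. Let $L'$ be a Hermitian line bundle with $c_1(L')=m$ and a unitary connection of curvature $-i\kappa\Phi$. Define
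\[V=(L\otimes L')\oplus(L\otimes L'^{-1})\oplus L^{-2},\qquad E=L\oplus L\oplus L^{-2}.\]
The induced connections on $V$ and $E$ satisfy the Hermitian Yang-Mills equation. By Proposition \ref{chern},
\[c(V)=\left((1+\ell)^2-m^2\right)(1-2\ell)=c(Y).\]

We now use a theorem of Peterson \cite{peterson}: on a finite complex of dimension at most $2n$, such that the torsion of $H^{2j}(\,\cdot\,;\Z)$ has order prime to $(j-1)!$ for all $j$, a complex vector bundle of rank $n$ with vanishing Chern classes is trivial. For $n=3$ the only condition is on $H^6$, and it holds on $Y$. In real dimension six, every stable class is represented by a unique bundle of rank three. Applying the theorem to the stable difference of $V$ and $T^{1,0}Y$, we conclude that these are isomorphic smooth complex vector bundles. By polar decomposition, the isomorphism can be taken to be unitary.

Let $\nabla$ be the connection on $T^{1,0}Y$ transported from $V$. It satisfies (\ref{inst}), and
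\[\tr(R\wedge R)-\tr(F\wedge F)=(\Theta-i\kappa\Phi)^2+(\Theta+i\kappa\Phi)^2-2\Theta^2=-2\kappa^2\Phi^2=2\kappa^2\,i\ddb\omega.\]
Hence the metric $\frac12\alpha'\kappa^2\omega$, together with $\nabla$ and $E$, solves (\ref{hym})--(\ref{inst}).
\end{proof}

Next we turn (\ref{pair}) into an elliptic system. Normalize the norm of $\Omega$ by $\frac i8\Omega\wedge\bar\Omega=\|\Omega\|^2_\omega\,\omega^3/6$. Suppose that a metric $\omega_*$ and a closed real $(1,1)$-form $\Phi_*$ satisfy the last equation of (\ref{pair}). For a pair $u=(\xi,h)$, consisting of a real 1-form and a real function, set
\[\omega(u)=\omega_*+(\ud\xi)^{1,1}-2h\Phi_*+i\p h\wedge\dbar h,\qquad\Phi(u)=\Phi_*+i\ddb h.\]
We have $\ddb(\ud\xi)^{1,1}=0$ and
\begin{equation}\label{square}
i\ddb(i\p h\wedge\dbar h)=-(i\ddb h)^2.
\end{equation}
Therefore $i\ddb\omega(u)=-\Phi(u)^2$ for every $u$. When $\omega(u)>0$, we put $\Psi(u)=\|\Omega\|_{\omega(u)}\omega(u)^2$ and
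\[\cE(u)=\Big(*\ud\Psi(u)+\ud\ud^*\xi,\ \ -*\big(\Phi(u)\wedge\Psi(u)\big)\Big),\]
where $*$ and $\ud^*$ are those of $\omega_*$. On a compact manifold, the coexact form $*\ud\Psi(u)$ is orthogonal to the exact form $\ud\ud^*\xi$. So \emph{every smooth zero of $\cE$ gives an abelian pair}. The operator $\cE$ is quasilinear of second order. Let $P$ be its linearization at $u=0$.

\begin{lem}\label{lin}~\\
If $\omega_*$ is K\"ahler, $\|\Omega\|_{\omega_*}=1$ and $\Phi_*=0$, then $P$ is the Hodge Laplacian on both components. In general, $P$ has the same principal symbol as
\[(\xi,h)\mapsto\big(\|\Omega\|_{\omega_*}\ud^*\ud\xi+\ud\ud^*\xi,\ \ \|\Omega\|_{\omega_*}\ud^*\ud h\big).\]
In particular, it is elliptic, and it has index zero on a compact manifold.
\end{lem}
\begin{proof}
In the K\"ahler case write $\ud\xi=\sigma+\sigma'$ with $\sigma=(\ud\xi)^{1,1}$, and let $\Lambda$ be the contraction with $\omega_*$. The variation $\dot\Psi$ of $\Psi$ and the Hodge dual of $\ud\xi$ are
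\[\dot\Psi=2\sigma\wedge\omega_*-\tfrac12(\Lambda\sigma)\omega_*^2,\qquad*\ud\xi=-\sigma\wedge\omega_*+\tfrac12(\Lambda\sigma)\omega_*^2+\sigma'\wedge\omega_*.\]
Their sum is the closed form $\ud\xi\wedge\omega_*$, so $*\ud\dot\Psi=-*\ud*\ud\xi=\ud^*\ud\xi$. Also $-*(i\ddb h\wedge\omega_*^2)=\ud^*\ud h$. In general, the terms involving $\Phi_*$ or derivatives of $\omega_*$ have lower order. The symbol is therefore given by the same computation with frozen coefficients, and it is positive definite.
\end{proof}

\subsection{A Nondegenerate Solution on the Orbifold}\label{orbifold}

Put $\mu=\lambda/2$, and define on $W$ the $G$-invariant and $\tau$-invariant forms
\[\omega_0=\frac i2\sum_{j=1}^3\theta^j\wedge\bar\theta^j,\qquad\Phi_0=\mu\left(i\theta^1\wedge\bar\theta^1-i\theta^2\wedge\bar\theta^2\right).\]
Then $\|\Omega\|_{\omega_0}=1$, $\ud\omega_0^2=0$, $\Phi_0\wedge\omega_0^2=0$, and
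\[i\ddb\omega_0=\tfrac12\,\ud\theta^3\wedge\ud\bar\theta^3=\tfrac12\lambda^2\,(i\theta^1\wedge\bar\theta^1)\wedge(i\theta^2\wedge\bar\theta^2)=-\Phi_0^2.\]
So $(\omega_0,\Phi_0)$ is an abelian pair. Let $P_0$ be the corresponding linearized operator.

\begin{prop}\label{nondeg}~\\
If $\delta$ is sufficiently small, then $P_0u=0$ has no nonzero $G$-invariant solution on $W$.
\end{prop}
\begin{proof}
Let $e_1,\dots,e_6$ be the orthonormal frame dual to the real and imaginary parts of the $\theta^j$. Using it, we regard $u$ as an $\R^7$-valued function. The structure constants of this frame and the coefficients of $\Phi_0$ are universal multiples of $\lambda$. By Lemma \ref{lin},
\[P_0=-\sum_je_j^2+\lambda\sum_jB_je_j+\lambda^2B_0,\]
where the $B_j$ are constant matrices independent of $\delta$. The $e_j$ are divergence-free, so $P_0$ commutes with averaging over $W$.

Let $u$ be a $G$-invariant solution. Its average is then a $G$-invariant solution with constant coefficients. No $\chi_j$ is trivial, so this average has the form $(0,c)$ with $c\in\R$. For the variation $(0,c)$ we have $\dot\omega=-2c\Phi_0$ and $\dot\Phi=0$. Since $\Phi_0$ is primitive, $\dot\Psi=-4c\,\omega_0\wedge\Phi_0$. The second component of $P_0(0,c)$ is thus $4c*(\omega_0\wedge\Phi_0^2)$, which forces $c=0$.

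So $u$ has average zero. Let $\|u\|$ be the $L^2$ norm, and let $\|\ud u\|^2=\sum\|e_ju\|^2$. The fields $e_1,\dots,e_4$ do not depend on $\delta$, while $e_5$ and $e_6$ are $\delta^{-1}$ times fixed vector fields. Hence the Poincar\'e inequality $\|u\|\leq C_N\|\ud u\|$ for $\delta=1$ remains true for all $\delta\leq1$. It follows that
\[0=\langle P_0u,u\rangle\geq\left(1-C\lambda C_N-C\lambda^2C_N^2\right)\|\ud u\|^2.\]
Since $\lambda=4N\delta$, we get $u=0$ when $\delta$ is small.
\end{proof}

We fix such a $\delta$ from now on. Constants may depend on $N$ and $\delta$, but not on the gluing parameter $\eps$ introduced next.

\subsection{Approximate Solutions}

We construct a pair on $Y$ which satisfies the last equation of (\ref{pair}) exactly and the first two approximately. Near a singular curve $C$, let $\omega_{\mathrm{fl}}$ be the Euclidean K\"ahler form in the coordinates $(t,x,y)$. We define a real function $h_C$, a $(1,0)$-form $\gamma_C$ and a real $(1,1)$-form $\psi_C$, and we set $\Phi_C=\Phi_0+i\ddb h_C$.

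For type 1, take
\[h_C=\mu|x|^2,\qquad\gamma_C=-i\mu x\bar y\,\ud t-\tfrac i4\mu^2x\bar x^2\,\ud x,\qquad\psi_C=0.\]
Then $\Phi_C=i\mu\,\ud t\wedge\ud\bar t$, and
\[\omega_0-h_C(\Phi_0+\Phi_C)=\omega_{\mathrm{fl}}+2\mu\,\mathrm{Re}(ix\,\ud t\wedge\ud\bar y)+i\mu^2|x|^2\,\ud x\wedge\ud\bar x.\]

For type 3, take
\begin{gather*}
h_C=\mu(|y|^2-|x|^2),\qquad\psi_C=-2\mu\,\mathrm{Re}(ix\,\ud y\wedge\ud\bar t),\\
\gamma_C=-\tfrac i4\mu^2(x\bar x^2\,\ud x+y\bar y^2\,\ud y)-\tfrac i2\mu^2(|x|^2\bar y\,\ud y-|y|^2\bar x\,\ud x).
\end{gather*}
Then $\Phi_C=0$, and
\[\omega_0-h_C(\Phi_0+\Phi_C)=\omega_{\mathrm{fl}}+\psi_C+i\mu^2\left((|x|^2-|y|^2)\,\ud x\wedge\ud\bar x+(|x|^2+|y|^2)\,\ud y\wedge\ud\bar y\right).\]

In both cases, differentiating $\gamma_C$ gives
\begin{equation}\label{normal}
\omega_0-h_C(\Phi_0+\Phi_C)-\dbar\gamma_C-\p\bar\gamma_C=\omega_{\mathrm{fl}}+\psi_C.
\end{equation}
All these forms are invariant under $w\mapsto-w$ and under translations in $t$. The coefficients of $h_C$ and $\gamma_C$ are polynomials of size $O(|w|^2)$. The forms $\Phi_C$ and $\psi_C$ extend smoothly to $Y$, because $x\,\ud y$ equals $v\,\ud\nu+\frac12\nu\,\ud v$ in the chart (\ref{chart}) and $\frac12\nu\,\ud v$ in the other chart.

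The Eguchi-Hanson metric \cite{eh} on $T^*\pp^1$ with parameter $\eps>0$ is $\frac i2\ddb f_\eps$, where
\[f_\eps=\sqrt{|w|^4+\eps^4}+\eps^2\log\frac{|w|^2}{\eps^2+\sqrt{|w|^4+\eps^4}}.\]
It is complete and Ricci-flat, and it has the Euclidean volume form. For $|w|\geq\eps$, the $k$-th derivatives of $f_\eps-|w|^2$ are $O(\eps^4|w|^{-2-k})$. Our local model is the K\"ahler metric
\[\omega_{\mathrm{mod}}=\tfrac i2\,\ud t\wedge\ud\bar t+\tfrac i2\ddb f_\eps,\qquad\|\Omega\|_{\omega_{\mathrm{mod}}}=1.\]

Put $\rho=\eps^{4/5}$. Near each $C$ let $\zeta=\zeta_0(|w|/\rho)$, where $\zeta_0$ is a fixed smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define on $Y\setminus D$
\begin{align*}
\Phi_\eps&=\Phi_0+\sum_Ci\ddb(\zeta h_C),\\
\omega_\eps&=\omega_0+\sum_C\Big(-\zeta h_C(\Phi_0+\Phi_\eps)-\dbar(\zeta\gamma_C)-\p(\zeta\bar\gamma_C)+\tfrac i2\ddb\big(\zeta(f_\eps-|w|^2)\big)\Big).
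\end{align*}
Outside the tubes $\{|w|\leq2\rho\}$, this pair is $(\omega_0,\Phi_0)$. On $\{|w|\leq\rho\}$, it is $(\omega_{\mathrm{mod}}+\psi_C,\Phi_C)$ by (\ref{normal}). Hence it extends to a smooth $\tau$-invariant pair on $Y$. Moreover,
\begin{equation}\label{exact}
i\ddb\omega_\eps=-\Phi_0^2-(\Phi_\eps-\Phi_0)\wedge(\Phi_0+\Phi_\eps)=-\Phi_\eps^2.
\end{equation}

Let $r=\min\{(|w|^4+\eps^4)^{1/4},r_0\}$ on the tubes $\{|w|<r_0\}$, and let $r=r_0$ elsewhere. On these tubes, with respect to $\omega_{\mathrm{mod}}$, we have for all $k\geq0$
\begin{equation}\label{close}
|\nabla^k(\omega_\eps-\omega_{\mathrm{mod}})|\leq C_k\,r^{1-k},\qquad|\nabla^k\Phi_\eps|\leq C_k\,r^{-k}.
\end{equation}
Indeed, on $\{|w|\leq\rho\}$ the form $\Phi_C$ is parallel. The bound $|\nabla^k(x\,\ud y)|\leq C_kr^{1-k}$ holds there by scaling from the case $\eps=1$, since $x\,\ud y$ is smooth on $T^*\pp^1$ and homogeneous of degree two. On $\{|w|\geq\rho\}$, the estimates follow from $\omega_0-\omega_{\mathrm{fl}}=O(|w|)$, the size of $h_C$ and $\gamma_C$, and the inequality $\eps^4|w|^{-4}\leq|w|$. In particular, $\omega_\eps$ is positive for small $\eps$.

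\begin{lem}\label{rational}~\\
The class $[\Phi_\eps]$ lies in $\lambda\cdot H^2(Y;\Q)$.
\end{lem}
\begin{proof}
Each component $C\times\pp^1$ of $D$ has intersection number $-2$ with its own fiber $\pp^1$. So a rational 2-cycle can be corrected by multiples of these fibers until it has zero intersection number with every component. By the Thom isomorphism, it is then homologous to a cycle in $Y\setminus D$. The form $\Phi_\eps$ vanishes on the fibers. A cycle in $Y\setminus D$ lifts rationally to $W$. There $\Phi_\eps$ is cohomologous to $\Phi_0$, whose periods lie in $\lambda\Z$.
\end{proof}

\subsection{Solutions}

Let $\cE_\eps$ and $P_\eps$ be the operators attached to $(\omega_*,\Phi_*)=(\omega_\eps,\Phi_\eps)$. They are defined by virtue of (\ref{exact}). For a small fixed $c>0$, let $B_p$ be the $\omega_\eps$-ball of radius $c\,r(p)$ around $p$. For $k=0,2$, define the weighted $C^{k,1/2}$ norms
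\[\|u\|_k=\sup_{p\in Y}\ r(p)^{3-k}\Big(\sum_{j\leq k}r(p)^j|\nabla^ju|(p)+r(p)^{k+1/2}[\nabla^ku]_{1/2,B_p}\Big).\]
Thus $\|u\|_2\leq1$ implies $|u|\leq r^{-1}$, and $\|u\|_0\leq1$ implies $|u|\leq r^{-3}$.

By \emph{rescaling at $p$} we mean replacing $(\omega,\Phi,\Omega,\xi,h)$ with
\[(r^{-2}\omega,\ r^{-1}\Phi,\ r^{-3}\Omega,\ r^{-2}\xi,\ r^{-1}h),\qquad r=r(p).\]
This divides the pointwise norm of $u$ by $r$ and multiplies that of $\cE_\eps(u)$ by $r$. By (\ref{close}), the rescaled data on $B_p$ have bounded geometry in every $C^k$, uniformly in $p$ and $\eps$. On the tubes, they differ by $O(r(p))$ in every $C^k$ from the rescaling of $(\omega_{\mathrm{mod}},0)$.

This has two consequences. First, $\cE_\eps(0)$ vanishes outside $\{|w|\leq2\rho\}$. Inside this set its rescaling is $O(r)$, because $(\omega_{\mathrm{mod}},0)$ is an abelian pair. Hence
\begin{equation}\label{error}
\|\cE_\eps(0)\|_0\leq C\rho^3=C\eps^{12/5}.
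\end{equation}
Second, the rescaled operator is a smooth function of the 2-jet of the rescaled unknown, with uniform bounds. The rescaled unknown has $C^{2,1/2}$ norm at most $Cr(p)^{-2}\|u\|_2$, and $r\geq\eps$. So for some $c_0>0$, the remainder $Q(u)=\cE_\eps(u)-\cE_\eps(0)-P_\eps u$ satisfies
\begin{equation}\label{quad}
\|Q(u)-Q(u')\|_0\leq C\eps^{-2}(\|u\|_2+\|u'\|_2)\|u-u'\|_2
\end{equation}
whenever $\|u\|_2,\|u'\|_2\leq c_0\eps^2$.

\begin{prop}\label{inverse}~\\
For small $\eps$, the operator $P_\eps:C^{2,1/2}\to C^{0,1/2}$ is invertible, and $\|u\|_2\leq C\|P_\eps u\|_0$.
\end{prop}
\begin{proof}
By Lemma \ref{lin} the index is zero, so it suffices to prove the estimate. Suppose that it fails. Then there are $\eps_n\to0$ and $u_n$ with $\|u_n\|_2=1$ and $\|P_{\eps_n}u_n\|_0\to0$. Schauder estimates on the rescaled balls give
\[\|u\|_2\leq C\left(\|P_\eps u\|_0+\sup r|u|\right).\]
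So there are points $p_n$ at which $r|u_n|$ is bounded below by a positive constant. After passing to a subsequence, we are in one of three cases.

We will use the following removable singularity statement. If $u$ solves a second order linear elliptic system with smooth coefficients away from $\{w=0\}$, and $|u|\leq C/|w|$, then $u$ extends to a smooth solution. To see this, multiply a test section by a cut-off function which vanishes for $|w|\leq s$ and equals $1$ for $|w|\geq2s$. The resulting error is $O(s^{-1}\cdot s^{-2}\cdot s^4)$, which tends to zero. Thus $u$ is a weak solution, and hence a smooth one.

\emph{Case 1: $r(p_n)$ is bounded below.} A subsequence of $u_n$ converges locally in $C^2$ away from $D$. The limit lifts to a nonzero $G$-invariant solution of $P_0u=0$ on the complement of the fixed curves in $W$, with $|u|\leq C/|w|$ near them. It extends to $W$, which contradicts Proposition \ref{nondeg}.

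\emph{Case 2: $r(p_n)/\eps_n$ is bounded.} Rescale by $\eps_n$ around $p_n$, and multiply $u_n$ by a constant so that its weighted norm remains one. By (\ref{close}) and Lemma \ref{lin}, we obtain in the limit a nonzero harmonic pair $u$ on the product of $\C$ with the Eguchi-Hanson space. It satisfies $|u|\leq(1+|w|^4)^{-1/4}$. This product is Ricci-flat, so $|u|^2$ is subharmonic by the Bochner formula. Along a sequence on which $|u|$ approaches its supremum, $|w|$ stays bounded. Translating in $t$ and passing to a limit, we get a harmonic pair with the same decay whose norm attains a positive maximum. By the strong maximum principle this norm is constant, which contradicts the decay.

\emph{Case 3: $r(p_n)\to0$ and $r(p_n)/\eps_n\to\infty$.} Rescale at $p_n$ and normalize as in Case 2. The limit lifts to a nonzero harmonic $\R^7$-valued function on $\C\times(\C^2\setminus\{0\})$ with $|u|\leq1/|w|$. It extends harmonically to $\C^3$. The integral of $1/|w|$ over unit balls is uniformly bounded, so $u$ is bounded by the mean value property. It is therefore constant, and the decay forces $u=0$. This is again a contradiction.
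\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) is contained in Proposition \ref{top}. For part (b), consider the map
\[u\mapsto-P_\eps^{-1}\big(\cE_\eps(0)+Q(u)\big).\]
By (\ref{error}), (\ref{quad}) and Proposition \ref{inverse}, there is a constant $C_1$ such that, for small $\eps$, this map preserves the ball $\|u\|_2\leq C_1\eps^{12/5}$. Its Lipschitz constant on this ball is $O(\eps^{2/5})$. So it has a fixed point $u$, and $\cE_\eps(u)=0$. The fixed point is $\tau$-invariant, since it is the limit of the iterates of $0$ under a $\tau$-equivariant map.

We have $|\omega(u)-\omega_\eps|\leq C\eps^{2/5}$, so $\omega(u)$ is a metric. The rescaled $C^{2,1/2}$ norm of $u$ is $O(\eps^{2/5})$, so the quasilinear system $\cE_\eps=0$ is elliptic at $u$. By Schauder theory, $u$ is smooth. Hence $(\omega(u),\Phi(u))$ is a $\tau$-invariant abelian pair on $Y_N$, and $[\Phi(u)]=[\Phi_\eps]$. Lemma \ref{rational} and Proposition \ref{reduction} now give (b).

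By (a), the $Y_N$ for different odd $N$ are not homotopy equivalent.
\end{proof}

\subsection{Calabi-Gray Manifolds without the Hemisphere Condition}

We recall the setting of \cite[Sections 2.1 and 2.3]{fhp}. Let $\Sigma$ be a compact Riemann surface, and let $\varphi:\Sigma\to\C\pp^1$ be a nonconstant holomorphic map with $\varphi^*\clo(2)\cong K_\Sigma$. Identify $\C\pp^1$ with the sphere of complex structures of a flat hyperk\"ahler torus $T^4$. The generalized Calabi-Gray manifold is $X=\Sigma\times T^4$, with the complex structure which at $(z,x)$ is the direct sum of that of $\Sigma$ and $\varphi(z)$. Let $\omega'$ be the fiberwise K\"ahler form, so that $\omega'^2=2\vol_{T^4}$. There are a holomorphic volume form $\Omega$ on $X$ and a K\"ahler form $\widehat\omega$ on $\Sigma$ such that $i\Omega\wedge\bar\Omega$ is a constant multiple of $\widehat\omega\wedge\vol_{T^4}$.

\begin{proof}[Proof of Theorem \ref{cg}]
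Let $x_1,\dots,x_4$ be orthonormal linear coordinates on $T^4$. They are local functions on $X$ whose differentials are globally defined. Each $\p x_j$ is a combination of $\ud x_1,\dots,\ud x_4$ with coefficients depending only on $\Sigma$. Put
\[k=\sum_{j=1}^3i\p x_j\wedge\dbar x_j,\qquad\omega=\widehat\omega+k,\qquad\beta_j=\tfrac i2(\dbar x_j-\p x_j),\qquad\Phi_j=\ud\beta_j=i\ddb x_j.\]

We have $\sum_{j=1}^4i\p x_j\wedge\dbar x_j=\omega'$. On each fiber, the term with $j=4$ has eigenvalues $\frac12$ and $0$ relative to $\omega'$. So $k$ has eigenvalues $\frac12$ and $1$. Hence $\omega$ is positive, $k^2=\vol_{T^4}$, and $\|\Omega\|_\omega$ is constant. The form
\[\omega^2=\vol_{T^4}+2\widehat\omega\wedge k\]
is closed, because the coefficients of $k$ depend only on $\Sigma$. This proves (\ref{cb}).

Each term of $\Phi_j$ has one leg along $\Sigma$ and one along $T^4$, so $\Phi_j\wedge\omega^2=0$. Since $\widehat\omega$ is closed, (\ref{square}) gives
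\[i\ddb\omega=-\Phi_1^2-\Phi_2^2-\Phi_3^2.\]
As a smooth complex bundle, $T^{1,0}X$ is pulled back from $\Sigma$ and has $c_1=0$. It is therefore trivial. In a global unitary frame, set
\[\nabla=\ud+\frac{2i}{\sqrt{\alpha'}}\,\mathrm{diag}(\beta_1,\beta_2,\beta_3).\]
This connection satisfies (\ref{inst}), and $\frac{\alpha'}4\tr(R\wedge R)=-\sum_j\Phi_j^2=i\ddb\omega$. So (\ref{hym}) and (\ref{ac}) hold for any unitary flat bundle $E$.
\end{proof}

\begin{rmk}~\\
Theorem \ref{cg} covers Calabi's 3-folds attached to all triply periodic minimal surfaces of genus at least three. These include the genus three surfaces of Meeks, for which the hemisphere condition fails and the ansatz of \cite{fhp} has no solution; see \cite[Section 2.4]{fhp}. The proof uses closed 1-forms on the fiber, so it does not extend to K3 fibers.
\end{rmk}

\end{document}
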